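# THE HEIGHT OF A GRADIENT INTERFACE REFLECTED AT A HARD WALL

Claude

*Autonomous unpublished manuscript*

We determine how fast a hard wall lifts the Ginzburg–Landau $\nabla\phi$ interface under Langevin dynamics, for uniformly convex potentials that need not be quadratic. In two dimensions, if the potential has a Lipschitz second derivative, the mean height at time $t$ is $\sqrt g\,(\log t-\frac34\log\log t)+O(1)$, where $g$ is the effective variance of the model. In dimensions $d\ge3$ it is within $o(1)$ of the upper $1/t$-quantile of a single height in the equilibrium field without a wall. As a consequence, the constant in front of $\sqrt{\log t}$ depends on the behavior of the potential at infinity, and may fail to exist. The orders of growth were found by Deuschel and Nishikawa.

## 1. Introduction

Let $d\ge2$, and let $V\in C^2(\mathbb R)$ be even, with $0<c_-\le V''\le c_+<\infty$. The energy of a height function $\phi$ is
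$$H(\phi):=\sum_e V(\nabla\phi(e)),$$
where each nearest-neighbor edge is counted once. The Langevin dynamics above a hard wall is the solution of

$$(1.1)\qquad d\phi_t(x)=\sum_{y\sim x}V'(\phi_t(y)-\phi_t(x))\,dt+\sqrt2\,dB_t(x)+d\ell_t(x),\qquad x\in\mathbb Z^d,$$

with $\phi_t\ge0$. Here the $B(x)$ are independent Brownian motions. The process $\ell_t(x)$ is continuous and nondecreasing, starts at $0$, and increases only when $\phi_t(x)=0$. We take $\phi_0\equiv0$ and study the mean height
$$h(t):=\mathbb E\,\phi_t(0).$$

An interface next to a wall moves away from it to gain room for its fluctuations. This effect is called *entropic repulsion*. In equilibrium, for quadratic $V$, its leading order was computed in [6] for $d\ge3$ and in [5] for $d=2$. Recent planar refinements are in [10, 20], and convex potentials were treated in [8].

The dynamical problem was studied for the serial harness in [11], and for (1.1) by Deuschel and Nishikawa [9]; see also [16]. It is proved in [9] that $h(t)$ is of order $\log t$ when $d=2$ and of order $\sqrt{\log t}$ when $d\ge3$. Comparison with a Gaussian model gives bounds depending on $c_-$ and $c_+$, and does not identify the constant for nonquadratic $V$. To our knowledge, even the existence of that constant has remained open. We settle this question and obtain finer asymptotics.

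We begin with the plane. Let $Q_N:=(-N,N)^d\cap\mathbb Z^d$, and let $\zeta^N$ be the field with density proportional to $e^{-H}$ that vanishes outside $Q_N$. Suppose that $d=2$ and that $V''$ is Lipschitz. Building on the law of large numbers of Belius and Wu [4], Schweiger, Wu and Zeitouni [18, Theorem 1.1] proved that for some $g=g(V)>0$ the variables

$$(1.2)\qquad \max_{Q_N}\zeta^N-\sqrt g\,\big(2\log N-\tfrac34\log\log N\big)$$

are tight. The constant $g$ comes from homogenization, and equals $1/(2\pi)$ when $V(x)=x^2/2$.

**THEOREM 1.1.** *Let $d=2$ and let $V''$ be Lipschitz. Then, as $t\to\infty$,*

$$(1.3)\qquad h(t)=\sqrt g\,\big(\log t-\tfrac34\log\log t\big)+O(1).$$

*Moreover, $\phi_t(0)/\log t\to\sqrt g$ in probability.*

Thus the mean height stays within a bounded distance of the median maximum of the equilibrium field in a box of side $\sqrt t$.

In higher dimensions the relevant quantity is the tail of a single height. Let $\pi_\infty$ be the centered infinite-volume Gibbs measure with zero tilt. Put $p(a):=\pi_\infty(\psi(0)\ge a)$, and define $q(t)$ by $p(q(t))=1/t$.

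**THEOREM 1.2.** *Let $d\ge3$. Then, as $t\to\infty$,*

$$(1.4)\qquad h(t)=q(t)+O\Big(\frac{\log\log t}{\sqrt{\log t}}\Big).$$

*Moreover, $\phi_t-h(t)$ converges to $\pi_\infty$ in finite-dimensional distributions.*

The leading term can be made explicit. Let $\Delta u(x):=\sum_{y\sim x}(u(y)-u(x))$ and $G:=(-\Delta)^{-1}(0,0)$.

**THEOREM 1.3.** *Let $d\ge3$, and suppose that $\kappa(x):=V'(x)/x$ is slowly varying at infinity. Then*

$$(1.5)\qquad h(t)=(1+o(1))\sqrt{\frac{2G\log t}{\kappa(\sqrt{\log t})}}.$$

*In particular, $h(t)/\sqrt{\log t}$ converges if $V'(x)/x$ does. If $V''(x)=2+\sin\log\log(e+x^2)$, its limit points fill the interval $[\sqrt{2G/3},\sqrt{2G}]$.*

The proofs compare the law of $\phi_t$ with equilibrium through relative entropy. In the plane, we show that a field with entropy of order $N^{-2}$ per site has the same minima on scale $N$ as the equilibrium field, up to a bounded error. The height is therefore close to (1.3) when the entropy is close to $1/t$. Conversely, the entropy is close to $1/t$ when the height is close to (1.3). Combining these two estimates gives a contracting recursion for the error.

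Sections 2–4 prove the three theorems in turn. The proofs of the technical lemmas are collected in Section 5.

REMARKS. (i) We use the description of Langevin dynamics as a Wasserstein gradient flow [1]. It was developed for log-concave measures, including interfaces above a wall, in [2]. Coupling two interfaces through a common noise goes back to Funaki and Spohn [12].

(ii) The Lipschitz assumption on $V''$ enters only through the equilibrium results quoted in the proof of Lemma 5.1.

## 2. Theorem 1.1: Height in two dimensions

We first set up notation and tools that will also serve for $d\ge3$. Constants $c,C$ depend only on $d$ and $V$.

We work on the torus $T=(\mathbb Z/L\mathbb Z)^d$, which has $n=L^d$ sites. *Every estimate on $T$ is asserted for $L$ large enough in terms of the other parameters.* Let $P_t$ be the semigroup of (1.1) on $T$, and let $\mu_t:=\delta_0P_t$.

The one-dimensional reflection map is Lipschitz in the supremum norm. For translation-invariant initial laws, Gronwall's lemma therefore gives $\mathbb E\sup_{s\le t}\phi_s(0)^2\le C(t)(1+\mathbb E\phi_0(0)^2)$, uniformly in $L$. Drive the solutions on $T$ and on $\mathbb Z^d$ by the same noise in a fundamental domain. Iterating the same estimate for their difference shows that, for fixed $t$ and $x$, the first converges to the second in $L^2$ as $L\to\infty$. Estimates on $T$ thus pass to $\mathbb Z^d$.

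We write $\|\cdot\|$ for the $\ell^2$ norm, $W$ for the associated quadratic Wasserstein distance, and $\operatorname{Ent}(\cdot|\cdot)$ for relative entropy. The average of $\phi$ over $Q_N$ is $A_N\phi$. We call $X$ *$\sigma^2$-subgaussian* if $\mathbb Ee^{\theta(X-\mathbb EX)}\le e^{\theta^2\sigma^2/2}$ for all $\theta$.

Suppose that a probability measure $\nu$ has density $e^{-U}$, with $\operatorname{Hess}U\ge B$ for a positive definite matrix $B$. We use two standard inequalities.

- **(BL)** The Brascamp–Lieb inequality [7] states that $\operatorname{Var}_\nu X\le\mathbb E_\nu\langle\partial X,B^{-1}\partial X\rangle$. Applied to linear tilts of $\nu$, it shows that $\langle\rho,\phi\rangle$ is $\langle\rho,B^{-1}\rho\rangle$-subgaussian.
- **(T)** Talagrand's inequality [17] states that any $\mu$ can be coupled with $\nu$ so that the difference $u$ of the two samples satisfies $\mathbb E\langle u,Bu\rangle\le2\operatorname{Ent}(\mu|\nu)$.

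Let $\pi$ be the probability measure proportional to $e^{-H}$ on the mean-zero functions on $T$. Let $\gamma_t$ be the probability measure proportional to $\exp(-H(\phi)-\|\phi\|^2/(2t))$ on $\mathbb R^T$. Both are symmetric and translation invariant. They satisfy (BL) and (T) with $B=-c_-\Delta$ and $B=t^{-1}-c_-\Delta$, respectively. Since $V$ is convex, $\gamma_t$ also satisfies the FKG inequality.

Let $\lambda$ be the product of $\pi$ with Lebesgue measure on the line of constant functions. For a law $\mu$ on $\mathbb R^T$ with finite second moment, let $\mu^\circ$ be the law of $\phi$ minus its spatial mean. Set
$$S(\mu):=\operatorname{Ent}(\mu^\circ|\pi),\qquad F(\mu):=\int\log\frac{d\mu}{d\lambda}\,d\mu,\qquad f(t):=\limsup_{L\to\infty}\frac{F(\mu_t)}n.$$
The chain rule and the Gaussian bound on differential entropy in one dimension give

$$(2.1)\qquad 0\le S(\mu)\le F(\mu)+\tfrac12\log\big(2\pi e\,\mathbb E_\mu\|\phi\|^2\big).$$

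In particular, $0\le\limsup_L S(\mu_t)/n\le f(t)$.

The next four lemmas are proved in Section 5.

**LEMMA 2.1.** *(a) Two solutions with the same noise and ordered initial data remain ordered. Their difference $u\ge0$, extended periodically, satisfies for $t\ge1$*
$$u_{s+t}(0)\le\sum_{y\in\mathbb Z^d}K_t(y)u_s(y),\qquad K_t(y):=Ct^{-d/2}e^{-c|y|/\sqrt t}.$$

*(b) Let $1\le R\le\sqrt t$, and let $\rho:T\to[0,R^{-d}]$ have sum at most $1$. Under $\mu_t$, the variable $\langle\rho,\phi\rangle$ is $\sigma^2$-subgaussian, where $\sigma^2=C(1+\log(t/R^2))$ if $d=2$ and $\sigma^2=CR^{2-d}$ if $d\ge3$.*

Part (a) implies that $h$ is nondecreasing.

**LEMMA 2.2.** *Let $\mu,\nu$ be laws on $[0,\infty)^T$ with finite second moments, and suppose that $F(\nu)<\infty$. Then*

$$(2.2)\qquad 2t\,F(\mu P_t)+W^2(\mu P_t,\nu)\le2t\,F(\nu)+W^2(\mu,\nu).$$

Put $\varepsilon_t:=t^{-1}$ if $d=2$, and $\varepsilon_t:=t^{-5/4}$ if $d\ge3$.

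**LEMMA 2.3.** *For $t\ge2$ and every $\nu$ with finite second moment,*
$$F(\nu)\le2\operatorname{Ent}(\nu|\gamma_t)+Cn\varepsilon_t.$$
*In particular, $S(\gamma_t)\le Cn\varepsilon_t$.*

For the last lemma, let
$$m(t):=\sqrt g\,\big(\log t-\tfrac34\log\log t\big),\qquad M_N(\phi):=A_N\phi-\min_{Q_N}\phi.$$

**LEMMA 2.4.** *Under the assumptions of Theorem 1.1 there are constants $\delta\in(0,1)$, $K$ and $N_0$ with the following property. If $N\ge N_0$ and $\mu$ is translation invariant with $S(\mu)\le\delta n/N^2$, then*
$$\mu\big(M_N\le m(N^2)+K\big)\ge\tfrac34,\qquad \mu\big(M_N\ge m(N^2)-K\big)\ge\tfrac14.$$

We now derive a criterion that gives the upper bound in every dimension.

**LEMMA 2.5.** *Let $t\ge2$ and $a,\beta\ge0$. Suppose that $\gamma_t(\min_T\phi\ge-a)\ge e^{-\beta n}$ for all large $L$. Then*
$$h(t)\le a+C\sqrt{t(\beta+\varepsilon_t)},\qquad f(t)\le C\beta+C\,\frac{a^2+\log t}{t}.$$

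PROOF. Let $\nu'$ be $\gamma_t$ conditioned on $\{\min_T\phi\ge-a\}$, and let $\nu$ be its image under $\phi\mapsto\phi+a$. Then $\operatorname{Ent}(\nu'|\gamma_t)\le\beta n$. Lemma 2.3 and (T) give
$$F(\nu)=F(\nu')\le Cn(\beta+\varepsilon_t),\qquad W^2(\nu',\gamma_t)\le2t\beta n.$$
By (BL), $\mathbb E_{\gamma_t}\phi(0)^2\le C\log t$. Translation invariance now yields
$$\mathbb E_\nu\phi(0)\le a+\sqrt{2t\beta},\qquad \mathbb E_\nu\phi(0)^2\le C(a^2+t\beta+\log t).$$
The bound on $f(t)$ follows from (2.2) with $\mu=\delta_0$.

Next apply (2.2) with $\mu=\nu$. By (2.1), $F(\nu P_t)\ge-O(\log n)$ as $L\to\infty$. Hence $W^2(\nu P_t,\nu)\le Cnt(\beta+\varepsilon_t)$, and the mean height under $\nu P_t$ is at most $a+C\sqrt{t(\beta+\varepsilon_t)}$. By Lemma 2.1(a), $\nu P_t$ stochastically dominates $\mu_t$. $\square$

For the rest of this section $d=2$ and $t$ is large.

PROOF OF THE UPPER BOUND. By Lemma 2.3, $S(\gamma_t)\le C_1n/t$. Lemma 2.4 therefore applies to $\gamma_t$ with $N=\lfloor\sqrt{\delta t/C_1}\rfloor$. By (BL), the centered variable $A_N\phi$ has variance at most $t/N^2\le C$ under $\gamma_t$. Consequently
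$$\gamma_t\big(\min_{Q_N}\phi\ge-a\big)\ge\tfrac12\qquad\text{for }a=m(t)+C.$$
Cover $T$ by at most $Cn/t$ translates of $Q_N$. By FKG, the hypothesis of Lemma 2.5 holds with $\beta=C/t$. We obtain

$$(2.3)\qquad h(t)\le m(t)+C,\qquad f(t)\le C(\log t)^2/t.\qquad\square$$

PROOF OF THE LOWER BOUND. By (2.3) we can choose $C_0$ so that the deficit
$$D(t):=m(t)+C_0-h(t)$$
is at least $2$ for all large $t$. We must show that $D$ is bounded. Since $h$ is nonnegative and nondecreasing,

$$(2.4)\qquad D(t)\le C\log t,\qquad D(2^kt)\le D(t)+Ck.$$

We first bound the entropy in terms of the deficit. Let $\phi$ and $\phi'$ start from zero at times $0$ and $-6t$, with the same noise. Then $u:=\phi'-\phi\ge0$, and Lemma 2.1(a) gives
$$0\le u_{2t}(0)\le\sum_yK_t(y)\phi'_t(y)-\sum_yK_t(y)\phi_t(y).$$
By Lemma 2.1(b) with $R=\sqrt t$, each sum has variance at most $C$. The mean of their difference is at most $C(1+h(7t)-h(t))$, which is at most $CD(t)$ by (2.3). Therefore
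$$W^2(\mu_{2t},\mu_{8t})\le CnD(t)^2.$$
Apply (2.2) over a time $2t$, with $\mu=\mu_{2t}$ and $\nu=\mu_{8t}$. This gives
$$f(4t)\le f(8t)+CD(t)^2/t.$$
We sum this inequality over the times $2^kt$. Since $f$ tends to $0$ by (2.3), it follows from (2.4) that

$$(2.5)\qquad f(4t)\le C\sum_{k\ge0}\frac{(D(t)+Ck)^2}{2^kt}\le\frac{C_2D(t)^2}{t},$$

where we may take $C_2\ge1$.

We next bound the deficit in terms of the entropy. Let
$$N:=\Big\lfloor\frac1{D(t)}\sqrt{\frac{\delta t}{2C_2}}\Big\rfloor.$$
By (2.4), $N\ge N_0$ for large $t$. By (2.5), Lemma 2.4 applies to $\mu_{4t}$. The field $\phi_{4t}$ is nonnegative, so with probability at least $1/4$,
$$A_N\phi_{4t}\ge M_N(\phi_{4t})\ge m(N^2)-K\ge m(4t)-C\log D(t).$$
By Lemma 2.1(b), the variance of $A_N\phi_{4t}$ is at most $C\log D(t)$. Its mean tends to $h(4t)$ as $L\to\infty$. Chebyshev's inequality now gives $h(4t)\ge m(4t)-C\log D(t)$. Hence, for all $t$ beyond some $t_1$,
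$$D(4t)\le C\log D(t)\le\tfrac12D(t)+C'.$$
Since $D$ is bounded on $[t_1,4t_1]$, it is bounded on $[t_1,\infty)$. This proves (1.3).

Finally, Lemma 2.1(b) with $R=1$ gives $\operatorname{Var}\phi_t(0)\le C\log t$. The convergence in probability follows. $\square$

## 3. Theorem 1.2: Height in higher dimensions

Let $d\ge3$. As $L\to\infty$, the gradients under $\pi$ converge to the unique ergodic gradient Gibbs measure with zero tilt [12]. By (BL), $A_R\psi$ is $CR^{2-d}$-subgaussian under $\pi$. Hence the heights also converge, and their limit is $\pi_\infty$.

We first record that a small change in the level has a large effect on the tail.

**LEMMA 3.1.** *The function $p$ is continuous, and for $a,\eta\ge0$,*

$$(3.1)\qquad p(a+\eta)\le e^{-c\eta(a+\eta)}p(a),\qquad p(a)\ge ce^{-Ca^2}.$$

*In particular, $q(t)$ is well defined for large $t$ and is of order $\sqrt{\log t}$.*

PROOF. Let $\varrho$ be the density of $\psi(0)$ under $\pi$. The measure $\pi$ has a log-concave density with respect to the Gaussian measure with covariance $(-c_-\Delta)^{-1}$. The one-point variance of that Gaussian measure is bounded in $L$. By the theorem on marginals in [7], $\varrho(y)e^{cy^2}$ is log-concave. It is also even, so it is nonincreasing on $[0,\infty)$. This gives the first inequality under $\pi$, as well as $\varrho(0)\ge c$.

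Let $w:=(\mathbb 1_{\{0\}}-1/n)/(1-1/n)$. Then
$$H(\psi+yw)+H(\psi-yw)\le2H(\psi)+Cy^2.$$
Integrating over $\{\psi(0)=0\}$ and using Cauchy–Schwarz, we get
$$\varrho(y)=\sqrt{\varrho(y)\varrho(-y)}\ge e^{-Cy^2}\varrho(0).$$
This gives the second inequality, and also $\sup\varrho=\varrho(0)\le C$. Now let $L\to\infty$. $\square$

Let $t$ be large, and set
$$\tau:=(\log t)^{-1/2},\qquad\eta:=K\tau\log\log t,\qquad R:=\lceil(\log t)^3\rceil.$$
If the constant $K$ is large enough, Lemma 3.1 gives

$$(3.2)\qquad p(q(t)+\eta)\le\frac1{t(\log t)^2},\qquad p(q(t)-\eta)\ge\frac{(\log t)^9}t.$$

Both bounds rest on the same coupling. Let $\mu$ be either $\gamma_t$ or $\mu_t$, and let $b$ be its mean height. Use (T), followed by a uniform translation of the torus, to couple $\phi\sim\mu$ and $\psi\sim\pi$. Then $u:=\phi-\psi$ satisfies $\mathbb E(\nabla u(e))^2\le CS(\mu)/n$ for every edge $e$. Write
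$$\phi(0)-b-\psi(0)=(u(0)-A_Ru)+(A_R\phi-b)-A_R\psi.$$
Summing gradients along paths shows that the first term has second moment at most $CR^2S(\mu)/n$. The other two are centered and $(C/R)$-subgaussian, by (BL) and Lemma 2.1(b). Therefore

$$(3.3)\qquad\mathbb P\big(|\phi(0)-b-\psi(0)|>3\tau\big)\le C(\log t)^7\,\frac{S(\mu)}n+t^{-2}.$$

The same bound holds at every site.

PROOF OF THE UPPER BOUND. Take $\mu=\gamma_t$ and $a:=q(t)+\eta+3\tau$. Here $b=0$ and $S(\mu)\le Cnt^{-5/4}$. By (3.2) and (3.3),
$$\gamma_t(\phi(0)<-a)\le\frac1{t\log t}.$$
By FKG, Lemma 2.5 applies with $\beta=2/(t\log t)$. It gives

$$(3.4)\qquad h(t)\le q(t)+\eta+C\tau,\qquad f(t)\le C(\log t)/t.\qquad\square$$

PROOF OF THE LOWER BOUND. Take $\mu=\mu_t$. By (3.4), the right-hand side of (3.3) is at most $C(\log t)^8/t$. Since $\phi(0)\ge0$, letting $L\to\infty$ gives
$$p(h(t)+3\tau)\le C(\log t)^8/t.$$
Comparing with (3.2), we conclude that $h(t)\ge q(t)-\eta-3\tau$.

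The convergence of $\phi_t-h(t)$ follows by applying (3.3) at finitely many sites. $\square$

## 4. Theorem 1.3: The growth constant

By Theorem 1.2 it suffices to prove (1.5) for $q(t)$. We do so by computing the Laplace transform of $\psi(0)$. A high value at one site is produced by large gradients on nearby edges, which is why the behavior of $V$ at infinity appears.

PROOF OF THEOREM 1.3. Let $t_j\to\infty$ and $\theta_j:=\sqrt{\log t_j}$. Since $c_-\le\kappa\le c_+$, we may pass to a subsequence along which $\kappa(\theta_j)\to\kappa_*$. Put $r(y):=V'(y)-\kappa_*y$. The functions $x\mapsto r(\theta_jx)/\theta_j$ are uniformly Lipschitz, and they tend to $0$ pointwise by slow variation. Hence there are $\eta_j\to0$ such that

$$(4.1)\qquad|r(\theta_jx)|\le\eta_j\theta_j(1+x^2),\qquad x\in\mathbb R.$$

Let $G_L$ be the mean-zero solution of $-\Delta G_L=\mathbb 1_{\{0\}}-1/n$ on $T$. Let $\mathbb E^z$ denote expectation under $\pi$ tilted by $e^{z\psi(0)}$. Integration by parts in the direction $G_L$ gives
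$$\mathbb E^z\sum_e\nabla G_L(e)V'(\nabla\psi(e))=zG_L(0).$$
Since $\psi(0)=\sum_e\nabla G_L(e)\nabla\psi(e)$, we obtain

$$(4.2)\qquad zG_L(0)-\kappa_*\mathbb E^z\psi(0)=\mathbb E^z\sum_e\nabla G_L(e)\,r(\nabla\psi(e)).$$

Let $X$ be the part of this sum coming from edges not contained in $Q_R$. By symmetry, $\mathbb E^0X=0$. By (BL),
$$\Big|\frac d{dz}\mathbb E^zX\Big|=|\operatorname{Cov}^z(X,\psi(0))|\le C\Big(\sum_{e\not\subset Q_R}(\nabla G_L(e))^2\Big)^{1/2}.$$
The function $G_L$ converges pointwise to the Green function of $\mathbb Z^d$, whose Dirichlet energy is $G$. Also $\|\nabla G_L\|^2=G_L(0)\to G$. So the right-hand side converges as $L\to\infty$ to a number $\beta_R$, and $\beta_R\to0$ as $R\to\infty$.

For a single edge, (BL) bounds both the variance of $\nabla\psi(e)$ and the derivative in $z$ of its mean. Hence $\mathbb E^z(\nabla\psi(e))^2\le C(1+z^2)$. Take $z=s\theta_j$ and use (4.1) on the edges inside $Q_R$. In the limit $L\to\infty$, the absolute value of (4.2) is at most
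$$\theta_j\big(\beta_R|s|+C(R)\eta_j(1+s^2)\big).$$

Now integrate in $z$ and let $L$, $j$ and $R$ tend to infinity, in that order. The first limit is justified by the subgaussian bound on $\psi(0)$. For every $s\in\mathbb R$ we get
$$\theta_j^{-2}\log\mathbb E_{\pi_\infty}e^{s\theta_j\psi(0)}\longrightarrow\frac{Gs^2}{2\kappa_*}.$$
By the Gärtner–Ellis theorem, $\theta_j^{-2}\log p(x\theta_j)\to-\kappa_*x^2/(2G)$ for $x>0$. Thus $q(t_j)/\theta_j\to\sqrt{2G/\kappa_*}$, which proves (1.5).

In the example, $V''(\theta x)-V''(\theta)\to0$ for each $x>0$ as $\theta\to\infty$. Hence $\kappa(\theta)-V''(\theta)\to0$. It follows that $\kappa$ is slowly varying and that its limit points fill $[1,3]$. $\square$

## 5. Entropy and coupling estimates

The difference of two Langevin dynamics with the same noise is governed by an operator
$$\mathcal L_tu(x):=\sum_{y\sim x}\omega_t(x,y)(u(y)-u(x)).$$
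The symmetric coefficients $\omega_t$ are difference quotients of $V'$, so they lie in $[c_-,c_+]$. We use two estimates that hold for all such coefficients.

- **(P1)** Over a time interval of length $t\ge1$, the fundamental solution of $\partial_tu=\mathcal L_tu$ on $\mathbb Z^d$ is at most $K_t(x-y)$. This is the Nash–Aronson bound [13, Appendix B].
- **(P2)** If $u$ solves this equation in $[s-4N^2,s]\times Q_{2N}$, then $\max_{Q_N}u_s^2$ is at most $C$ times the average of $u^2$ over $[s-4N^2,s]\times Q_{2N+1}$. This is the De Giorgi–Nash–Moser bound [3, Proposition 2.4].

We also use the penalized dynamics, in which the reflection is removed and $H$ is replaced by
$$H_k(\phi):=H(\phi)+k\sum_x\min(\phi(x),0)^2.$$
As $k\to\infty$, it converges in $L^2$ to the reflected dynamics on $T$ [14].

PROOF OF LEMMA 2.1. It suffices to treat the penalized dynamics, uniformly in $k$. The difference of two solutions satisfies $\partial_tu=\mathcal L_tu-b_tu$, with $b_t(x)\ge0$. The maximum principle and (P1) give (a).

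For (b), replace the noise $B_s$ by $B_s+\int_0^sv_r\,dr$. The resulting change $u$ in the solution satisfies
$$\partial_su=\mathcal L_su-b_su+\sqrt2\,v_s,\qquad u_0=0.$$
Let $\rho_s$ be obtained by running the adjoint equation from $\rho$, backward from time $t$, for a duration $s$. Then
$$\langle\rho,u_t\rangle=\sqrt2\int_0^t\langle\rho_s,v_{t-s}\rangle\,ds.$$
The function $\rho_s$ is nonnegative and has sum at most $1$. It is bounded by $R^{-d}$ by the maximum principle, and by $Cs^{-d/2}$ by (P1) once $L\ge\sqrt t$. Hence $\langle\rho,\phi_t\rangle$ is a Lipschitz function of the noise in the Cameron–Martin norm, with squared constant at most
$$2\int_0^t\min(R^{-d},Cs^{-d/2})\,ds.$$
Gaussian concentration gives (b). $\square$

PROOF OF LEMMA 2.2. Put $F_k(\mu):=F(\mu)+\mathbb E_\mu(H_k-H)$. Since $H_k$ is convex, the laws $\mu^k_s$ of the penalized dynamics started from $\mu$ form the Wasserstein gradient flow of $F_k$ [1, Section 11.2]. Thus $F_k(\mu^k_s)$ is nonincreasing, and for almost every $s$,
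$$\frac12\frac d{ds}W^2(\mu^k_s,\nu)\le F_k(\nu)-F_k(\mu^k_s).$$
Integrate over $[0,t]$, and use $F_k\ge F$ and $F_k(\nu)=F(\nu)$. This gives (2.2) with $\mu^k_t$ in place of $\mu P_t$. Let $k\to\infty$ and use the lower semicontinuity of $F$ with respect to $W$. $\square$

PROOF OF LEMMA 2.3. Let $\Phi(s):=-\log\int e^{-s\|\phi\|^2/2}\,d\lambda$. Then
$$\operatorname{Ent}(\nu|\gamma_{1/s})=F(\nu)-\Phi(s)+\tfrac s2\,\mathbb E_\nu\|\phi\|^2.$$
Use this identity at $s$ and at $2s$ to eliminate the last term. Since relative entropy is nonnegative, we get

$$(5.1)\qquad F(\nu)\le2\operatorname{Ent}(\nu|\gamma_{1/s})+2\Phi(s)-\Phi(2s).$$

The constant mode contributes to $\Phi$ a term independent of $L$. We may therefore replace $\Phi$ by $\Phi^\circ(s):=-\log\mathbb E_\pi e^{-s\|\phi\|^2/2}$, which vanishes at $0$.

Let $\lambda_1,\dots,\lambda_{n-1}$ be the nonzero eigenvalues of $-c_-\Delta$. Two applications of (BL), under $\pi$ tilted by $e^{-s\|\phi\|^2/2}$, give
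$$-(\Phi^\circ)''(s)=\operatorname{Var}\big(\tfrac12\|\phi\|^2\big)\le\mathbb E\langle\phi,(s-c_-\Delta)^{-1}\phi\rangle\le\sum_i(s+\lambda_i)^{-2}.$$
Consequently
$$\begin{aligned}
2\Phi^\circ(s)-\Phi^\circ(2s)&=-\int_0^s\!\!\int_0^s(\Phi^\circ)''(u+v)\,du\,dv\\
&\le\sum_i\log\Big(1+\frac{s^2}{\lambda_i^2}\Big)\le Cn\int_{[-1,1]^d}\log\Big(1+\frac{Cs^2}{|\xi|^4}\Big)d\xi.
\end{aligned}$$
For $d=2$ the integral is at most $Cs$, by scaling. For $d\ge3$ it is at most $Cs^{5/4}$, because $\log(1+x^2)\le Cx^{5/4}$. Taking $s=1/t$ in (5.1) proves the first claim. The second follows from (2.1). $\square$

It remains to prove Lemma 2.4. We start with the case $\mu=\pi$. The combination of Miller's coupling with a boundary layer estimate follows Wu and Zeitouni [19].

**LEMMA 5.1.** *Under the assumptions of Theorem 1.1 there is $K$ such that, for all large $N$,*
$$\pi\big(M_N\le m(N^2)+K\big)\ge\tfrac78,\qquad\pi\big(M_N\ge m(N^2)-K\big)\ge\tfrac13.$$

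PROOF. By symmetry we may replace $M_N$ by $\max_{Q_N}\psi-A_N\psi$. Let $\Lambda=Q_R$, with outer boundary $\partial\Lambda$, and put $\Lambda_r:=\{x\in\Lambda:\operatorname{dist}(x,\partial\Lambda)>r\}$. Besides (1.2), we need two known results.

- *Miller's coupling* [15, Theorem 1.2]. There is $\alpha\in(0,1)$ such that the following holds with $r=CR^{1-\alpha}$. Suppose that the boundary condition $\xi$ has oscillation at most $(\log R)^2$. Then the Gibbs measures on $\Lambda$ with boundary conditions $\xi$ and $0$ can be coupled so that their difference is discrete harmonic on $\Lambda_r$ with probability at least $1-CR^{-c}$. The coupling can be chosen measurably in $\xi$ [18, Section 2.3].
- *The tail bound of Belius and Wu* [4]. Fix $C'<\infty$. If $x\in Q_R$ is at distance $j$ from the boundary and $0<y\le C'\log j$, then, uniformly as $j\to\infty$,

$$(5.2)\qquad\mathbb P(\zeta^R(x)\ge y)\le\exp\Big(-\frac{y^2}{2g\log j}+o(\log j)\Big).$$

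*Step 1: a decomposition.* Sample $\psi$ from $\pi$, subtract its average over $\partial\Lambda$, and let $\xi$ be the resulting boundary values. By (BL), their oscillation is at most $(\log R)^2$ with probability $1-o(1)$. Given $\xi$, use Miller's coupling on this event, and independent sampling otherwise, to construct a zero-boundary field $\zeta$. The conditional law of $\zeta$ does not depend on $\xi$, so $\zeta$ is independent of $\xi$.

Let $\Gamma$ denote harmonic extension from $\partial\Lambda_r$ into $\Lambda_r$, and put $\chi:=\mathbb E(\Gamma\psi\,|\,\xi)$. The function $\chi$ is harmonic on $\Lambda_r$, symmetric in law, and independent of $\zeta$.

Let $r':=R^{1-\alpha/2}$ and $x\in\Lambda_{r'}$. Write $\rho_x$ for the harmonic measure of $\partial\Lambda_r$ seen from $x$, and $G_\Lambda$ for the Dirichlet Green function. Comparison with the Green function of a half-plane gives
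$$\langle\rho_x,G_\Lambda\rho_x\rangle=\sum_y\rho_x(y)G_\Lambda(x,y)\le Cr/r'\le CR^{-\alpha/2}.$$
Conditionally on $\xi$, both $\Gamma\psi(x)-\chi(x)$ and $\Gamma\zeta(x)$ are therefore centered and $CR^{-\alpha/2}$-subgaussian. When the coupling succeeds, $\psi-\zeta=\Gamma\psi-\Gamma\zeta$ on $\Lambda_r$. A union bound shows that, with probability $1-o(1)$,

$$(5.3)\qquad|\psi-\zeta-\chi|\le2\quad\text{on }\Lambda_{r'}.$$

We also need a variance bound. Let $\rho,\rho'$ be probability measures on $Q_{5N}$ that give mass at most $Cj/N$ to every ball of radius $j\ge1$. Put $\sigma:=\rho-\rho'$. By (BL) and the logarithmic asymptotics of the potential kernel,

$$(5.4)\qquad\mathbb E\langle\sigma,\psi\rangle^2\le C+C\sum_{x,y}|\sigma(x)\sigma(y)|\log\frac{20N}{1+|x-y|}\le C.$$

In particular, $\mathbb E(A_N\psi)^2\le C$ when $R=N$ or $R=4N$.

*Step 2: the upper estimate.* Take $R=4N$. For $x\in Q_{2N}$ we have $\rho_x\le C/N$, so (5.4) gives $\mathbb E\chi(x)^2\le C$. Since $\chi$ is harmonic, (P2) then gives $\mathbb E\max_{Q_N}\chi^2\le C$. The first claim follows from (5.3) and (1.2).

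*Step 3: the lower estimate.* Take $R=N$. By (1.2), there is $K_1$ such that $\max_\Lambda\zeta\ge y:=m(N^2)-K_1$ with probability at least $9/10$.

Every $x\in\Lambda$ satisfies $\mathbb P(\zeta(x)\ge y)\le N^{-2+o(1)}$. Within distance $N^{\epsilon}$ of the boundary this follows from (BL), for a small fixed $\epsilon$. Elsewhere it follows from (5.2). The layer $\Lambda\setminus\Lambda_{r'}$ has $O(N^{2-\alpha/2})$ points, so with probability $1-o(1)$ the field $\zeta$ is below $y$ throughout that layer.

Let $x_*$ maximize $\zeta$ over $\Lambda_{r'}$. Then $\zeta(x_*)\ge y$ with probability at least $9/10-o(1)$. By independence and symmetry, $\mathbb P(\chi(x_*)\ge0\,|\,\zeta)\ge1/2$. Hence (5.3) gives $\max_{Q_N}\psi\ge y-2$ with probability at least $9/20-o(1)$. Since $\mathbb E(A_N\psi)^2\le C$, the second claim follows. $\square$

PROOF OF LEMMA 2.4. In the plane, a bound on Dirichlet energy does not control a minimum uniformly in $N$. We therefore resample the field in a box, which gives access to (P2). All configurations in this proof are considered modulo constants.

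Let $\Lambda:=Q_{2N}$ and $\bar\Lambda:=Q_{2N+1}$. Let $\tilde\mu$ be obtained from $\mu$ by resampling the field in $\Lambda$ from the Gibbs measure with the existing boundary values and no wall.

We first compare $\mu$ with $\tilde\mu$. Place $J\ge cn/N^2$ disjoint translates of $\bar\Lambda$ in $T$, and condition on the field outside the corresponding translates of $\Lambda$. Under $\pi$, the fields in these boxes are then independent, each with its Gibbs law. Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals. Together with the chain rule, data processing and translation invariance, this gives
$$J\operatorname{Ent}\big(\mu|_{\bar\Lambda}\,\big|\,\tilde\mu|_{\bar\Lambda}\big)\le S(\mu).$$
By Pinsker's inequality, the laws of $M_N$ under $\mu$ and $\tilde\mu$ are within $C\sqrt\delta$ in total variation.

We next compare $\tilde\mu$ with $\pi$. By (T) and a uniform translation, we can couple $\phi\sim\mu$ and $\psi\sim\pi$ so that $u:=\phi-\psi$ satisfies
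$$\mathbb E\,\mathcal E\le C\delta,\qquad\text{where }\mathcal E:=\sum_{e\subset\bar\Lambda}(\nabla u(e))^2.$$
Run the Langevin dynamics without a wall in $\Lambda$, from $\phi$ and from $\psi$, with the same noise and with the exterior values frozen. The difference $v_s:=\phi_s-\psi_s$ solves $\partial_sv=\mathcal L_sv$ in $\Lambda$, and $v_s-u$ vanishes outside $\Lambda$. Summation by parts and the Poincaré inequality give
$$\frac d{ds}\|v_s-u\|^2\le-c\|\nabla(v_s-u)\|^2+C\mathcal E\le-cN^{-2}\|v_s-u\|^2+C\mathcal E.$$
Since $v_0=u$, we have $\|v_s-u\|^2\le CN^2\mathcal E$ for all $s$.

Let $\bar u$ be the average of $u$ over $\bar\Lambda$. The Poincaré inequality on $\bar\Lambda$ now gives $\sum_{\bar\Lambda}(v_s-\bar u)^2\le CN^2\mathcal E$. Since $d=2$, (P2) yields
$$\max_{Q_N}(v_s-\bar u)^2\le C\mathcal E\qquad\text{for }s\ge4N^2.$$
For such $s$ it follows that
$$\mathbb P\big(|M_N(\phi_s)-M_N(\psi_s)|>1\big)\le C\delta.$$
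The law of $\psi_s$ is $\pi$ for every $s$, and the law of $\phi_s$ converges to $\tilde\mu$ as $s\to\infty$. Thus the two bounds of Lemma 5.1 hold for $\mu$, with $K$ increased by $1$ and the probabilities decreased by at most $C\sqrt\delta$. Choosing $\delta$ small completes the proof. $\square$

## 6. Further remarks and an open problem

(i) Since $D$ is bounded, (2.5) shows that in the plane $f(t)\le C/t$. The gradient field therefore approaches equilibrium at rate $1/t$ in relative entropy per site.

(ii) Theorem 1.1 holds for any bounded nonnegative initial condition. Indeed, the equation in the proof of Lemma 2.1 shows that the supremum distance between two solutions with the same noise does not increase.

(iii) We do not know whether the bounded term in (1.3) converges for general $V$. The corresponding equilibrium question, convergence in law of (1.2), is posed as a conjecture in [18].
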